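\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{dfn}[lem]{Definition}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ca}{\mathcal C}
\newcommand{\ep}{\varepsilon}
\newcommand{\hd}{\dim_{\mathsf H}}

\begin{document}
\title[Cantor sets in an independent base]{Approximation and recurrence in Cantor sets with respect to an independent base}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quantitative recurrence, shrinking targets, Mahler's question, Hausdorff dimension.}
\subjclass[2020]{11J83, 11K55, 28A80, 37B20.}

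\begin{abstract}
Let $K$ be a missing-digit Cantor set in base $b$ and let $a\ge2$ be coprime to $b$. We study the points $x\in K$ whose orbit under multiplication by $a$ is, for infinitely many times $n$, within $a^{-\tau n}$ of $0$, or of $x$ itself. Under a local symmetry condition on the digits, we prove that for small $\tau>0$ these points form a set of Hausdorff dimension exactly
$$\hd K+\frac1{1+\tau}-1 .$$
This applies, for every such $a$, to the middle-fifth Cantor set and to all sets with one interior digit missing in a base $b\ge6$. The formula is the one conjectured by Bugeaud and Durand for the triadic Cantor set. For that set we prove it up to an error smaller than every power of $\tau$, for approximation in base $6$ and for recurrence in base $2$. We also show that dyadic approximation at any subexponential speed occurs on a subset of full dimension.
\end{abstract}
\maketitle

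\section{Introduction}

The speed at which an orbit approaches a given point, or returns to its starting point, is a Diophantine property of that orbit. For many expanding systems, the dimension of the set of points with a prescribed speed is known \cite{HV,TW,SW}. In the simplest case, the map $T_ax=ax \bmod 1$ with an integer $a\ge2$, the sets in question are
\begin{align*}
W_a(\tau)&=\big\{x\in[0,1]:\ \|T_a^nx\|<a^{-\tau n}\ \text{ for infinitely many } n\in\N\big\},\\
R_a(\tau)&=\big\{x\in[0,1]:\ \|T_a^nx-x\|<a^{-\tau n}\ \text{ for infinitely many } n\in\N\big\},
\end{align*}
where $\|\cdot\|$ is the distance to $\Z$. They consist of the numbers well approximated by fractions $p/a^n$ and $p/(a^n-1)$ respectively, and both have dimension $1/(1+\tau)$.

Mahler \cite{Ma} asked how well the points of the triadic Cantor set $\Ca$ can be approximated by rationals. The state of this question depends on the denominators that are allowed.
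\begin{itemize}
\item {\bf The base of the Cantor set.} Here the map preserves $\Ca$. One has
$$\hd(\Ca\cap W_3(\tau))=\hd(\Ca\cap R_3(\tau))=\frac{\hd\Ca}{1+\tau},$$
by Levesley, Salp and Velani \cite{LSV} and by the theorem of Seuret and Wang \cite{SW} on conformal iterated function systems, respectively.
\smallskip
\item {\bf All denominators.} B\'enard, He and Zhang \cite{BHZ} proved Khintchine's theorem for self-similar measures. He and Liao \cite{HL} then obtained the Hausdorff dimension for exponents close to the critical one.
\smallskip
\item {\bf An independent base.} Now the map does not preserve $\Ca$, and there is only one denominator at each scale.
\end{itemize}

This paper deals with the last situation. Its measure theory was recently completed, after partial results in \cite{ACY,Bak,Ban,DLWW}.

\begin{theoremalph}[Chow and Yu \cite{CY}]
Let $\psi:\N\to(0,\infty)$ be non-increasing. The set of $x\in\Ca$ with $\|2^nx\|<\psi(n)$ for infinitely many $n$ has Cantor measure $0$ or $1$ according as $\sum\psi(n)$ converges or diverges.
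\end{theoremalph}

The critical speeds in Theorem A are polynomial, whereas the dimension theory concerns exponential ones. Guided by a random model, Bugeaud and Durand \cite{BD} conjectured that when $a$ is not a power of $3$,
\begin{equation}\label{conj}
\hd(\Ca\cap W_a(\tau))=\hd\Ca+\frac1{1+\tau}-1
\end{equation}
as long as the right side is non-negative. The lower bound requires the existence of many fractions $p/a^n$ that are exponentially closer to the Cantor set than to each other. To our knowledge, no missing-digit set in a base coprime to $a$ was known to contain even one irrational point of $W_a(\tau)$, for any $\tau>0$.

We introduce the sets for which we prove the formula.

\begin{dfn}
Let $b\ge3$ and $D\subset\{0,\dots,b-1\}$ with $2\le\#D<b$. The \emph{missing-digit set} $K=K(b,D)$ consists of the sums $\sum_{j\ge1}x_jb^{-j}$ with all $x_j\in D$. We put
$$\kappa=\hd K=\frac{\log\#D}{\log b},\qquad s(\tau)=\kappa+\frac1{1+\tau}-1 .$$
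\end{dfn}

The set $K$ is unchanged when $b$ is replaced by a power $b^L$ and $D$ by the set of blocks of $L$ digits from $D$.

\begin{dfn}\label{dcentre}
A \emph{centre} of $K$ is a number $x_0=u/(b-1)$, where $b$ may first be replaced by a power, such that for some integer $h\ge1$ either
\begin{enumerate}
\item[(C1)] $\{u-h,\ u,\ u+h\}\subset D$, or
\item[(C2)] $u=0$ and $\{0,\ h-1,\ h,\ b-h-1,\ b-h,\ b-1\}\subset D$.
\end{enumerate}
\end{dfn}

In both cases the digits of $x_0$ can be moved independently by $\pm h$ without leaving $K$ modulo $1$. For example, $0$ is a centre of the middle-fifth set $K(5,\{0,1,3,4\})$. Our main result is the following.

\begin{thm}\label{t1}
Let $K=K(b,D)$ have a centre $x_0$. There is $\tau_0>0$ such that the following holds for every $a\ge2$ coprime to $b$ and every $0<\tau<\tau_0$.
\begin{enumerate}
\item If $a^nx_0\in\Z$ for some $n\ge1$, then $\hd(K\cap W_a(\tau))=s(\tau)$.
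\item If $(a^n-1)x_0\in\Z$ for some $n\ge1$, then $\hd(K\cap R_a(\tau))=s(\tau)$.
\end{enumerate}
In particular, if $0$ is a centre, both formulas hold for all $a$ coprime to $b$.
\end{thm}

The triadic Cantor set has no centre. A further argument still gives the formula to infinite order.

\begin{thm}\label{t2}
Let $K=\Ca$.
\begin{enumerate}
\item For every $k\ge1$ and all sufficiently small $\tau>0$, the numbers $\hd(\Ca\cap W_6(\tau))$ and $\hd(\Ca\cap R_2(\tau))$ lie in $[s(\tau)-\tau^k,\,s(\tau)]$.
\item If $\psi>0$ and $\log\psi(n)=o(n)$, the set of $x\in\Ca$ with $\|2^nx\|<\psi(n)$ for infinitely many $n$ has dimension $\log2/\log3$.
\end{enumerate}
\end{thm}

Some comments are in order.
\begin{itemize}
\item The formula says that the codimensions of $K$ and of $W_a(\tau)$, or $R_a(\tau)$, add. When $a=b$ it is the dimensions that multiply.
\smallskip
\item We do not prove \eqref{conj} in full. The exponent has to be small. For $\Ca$ itself the error $\tau^k$ remains, and we obtain no lower bound for $\Ca\cap W_2(\tau)$ with $\tau$ fixed.
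\smallskip
\item The usual Fourier method would need the frequencies $ka^n$, $k\ne0$, to contribute less than the frequency $0$. This is not known, and we only show that they contribute $e^{o(n)}$. That estimate combines the Subspace Theorem, a convolution inequality of Oberlin \cite{Ob}, and Samorodnitsky's idea \cite{Sa} of comparing noise with erasures.
\smallskip
\item The main point is to get a lower bound although the error term may exceed the main term. We regard the count as a holomorphic function of the digit probabilities. A centre gives one choice of probabilities for which all Fourier coefficients are non-negative, and the two-constants theorem carries the resulting lower bound to a measure of almost full dimension. Complex interpolation of partition functions is a familiar device in statistical mechanics and combinatorics \cite{Bar}.
\end{itemize}

Section \ref{s2} contains the Fourier estimate. The upper bounds are proved in Section \ref{s3}, the lower bound of Theorem \ref{t1} in Section \ref{s4}, and those of Theorem \ref{t2} in Section \ref{s5}. Applications are given in Section \ref{s6}.

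\section{Preliminaries}\label{s2}

\subsection{Cylinders and multipliers}

We identify $K$ with $D^{\N}$, which does not affect Hausdorff dimensions. For a word $v$ of length $|v|$, the cylinder $[v]$ is the set of points whose expansion begins with $v$. Let $\mu$ be the uniform product measure, so that $\mu[v]=b^{-\kappa|v|}$, and let $\mu_v$ be its normalized restriction to $[v]$. A ball of radius $r\le1$ centred on $K$ has $\mu$-measure comparable to $r^\kappa$. We write $\T=\mathbb R/\Z$, and $|A|$ for the Lebesgue measure of $A\subset\T$.

Throughout, $a\ge2$ is coprime to $b$. A \emph{multiplier} is an integer of the form
$$q=ga^n\qquad\text{or}\qquad q=g(a^n-1),$$
where $g$ is a fixed positive rational and $n$ is large. We put $N=\lfloor\log_bq\rfloor$. The symbol $o(1)$ refers to $n\to\infty$. Its rate, and the constants in $\ll$, may depend on all fixed parameters. The thresholds imposed on $\tau$ will never depend on $a$ or $g$. Note that $hq$ is a multiplier for every fixed integer $h\ge1$.

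\subsection{Digits of the multiples of $q$}

We use the following consequence of the Subspace Theorem. For a finite set $S$ of primes, let $|x|^*$ be the largest divisor of the integer $x\neq0$ with no prime factor in $S$.

\begin{theoremalph}[Evertse {\cite[Corollary 1]{Ev}}]
Let $m\ge1$, $C>0$ and $0\le d<1$. There are only finitely many integer tuples $(X_0,\dots,X_m)$ with greatest common divisor $1$, with sum $0$ and no vanishing proper non-empty subsum, such that $\prod_i|X_i|^*\le C(\max_i|X_i|)^d$.
\end{theoremalph}

It shows that boundedly many runs of zeros in the expansion of $kq$ cannot have total length much larger than the length of $k$. Applications of this kind are well known; see \cite{BK}.

\begin{lem}\label{lruns}
Fix $m\ge1$ and $0<\ep<1$. For $n$ large, all integers $0\le t_0<\dots<t_m\le N$ and $0<|k|\le b^{t_0}$ satisfy
$$|k|\prod_{i=1}^m\eta_i\ge q^{-\ep},\qquad\text{where }\ \eta_i=\max\big(\|kq/b^{t_i}\|,\ b^{t_{i-1}-t_i}\big).$$
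\end{lem}

\begin{proof}
Let $z_i$ be a residue of $kq$ modulo $b^{t_i}$ of least absolute value. Writing $kq$ as the sum of $z_0$, the differences $z_i-z_{i-1}$, and $kq-z_m$, we get $kq=y_0+\sum_{i=1}^{m+1}y_ib^{t_{i-1}}$ with integers
$$|y_0|\le b^{t_0},\qquad |y_i|\le2\eta_ib^{t_i-t_{i-1}}\ \ (1\le i\le m),\qquad |y_{m+1}|\le2|k|qb^{-t_m}.$$
Each of these bounds is at least $1$. Let $g=g_1/g_2$. Multiply by $g_2$ and, if $q=g(a^n-1)$, absorb $g_1k$ into $y_0$. We obtain an expression of the same form for $g_1ka^n$, with the same bounds up to constants.

Keep a minimal set of terms whose sum is $g_1ka^n$. The resulting relation has no vanishing proper subsum. Divide it by the greatest common divisor $G$ of its terms, and let $X$ be the largest absolute value of the new terms, so that $|k|q/G\ll X\ll q^2$. Write $G=G_1G_2$, where $G_1$ is composed of primes dividing $a$ and $G_2$ is coprime to $a$. Then $G_2$ divides $g_1k$, and $G_1$ divides each retained $y_i$, of which there is at least one. With $S$ the set of primes dividing $ab$, the product $\Pi$ in Theorem B therefore satisfies
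$$1\le\Pi\ll\frac{|k|}{G}\cdot|k|q\prod_i\eta_i\ll X\,|k|\prod_i\eta_i .$$
If the lemma fails, then $X\gg q^{\ep}$ and $\Pi\ll X^{1-\ep/2}$. By Theorem B this can happen for only finitely many $n$.
\end{proof}

\subsection{A convolution inequality}

Fix $0<\rho<1$. Let $\nu_L$ be the law of $\sum_{i<L}\xi_ib^i$, where the $\xi_i$ are independent, equal to $1$ with probability $\rho$ and to $0$ otherwise. Let $U_L$ be the uniform law on $\{0,\dots,b^L-1\}$. For $\alpha\in\T$, denote by $\nu_L^\alpha$ and $U_L^\alpha$ their images in $\T$ under $A\mapsto A\alpha$.

\begin{lem}\label{lconv}
There is $\lambda=\lambda(b,\rho)\in(0,1)$ such that, for all $L\ge1$, $\alpha\in\T$ and non-negative $f\in L^2(\T)$,
$$\|f*\nu_L^\alpha\|_2\le2\,\|f*U_L^\alpha\|_2^{\lambda}\,\|f\|_2^{1-\lambda}.$$
\end{lem}

\begin{proof}
Norms on finite groups refer to the uniform probability. Following Oberlin \cite{Ob}, we first find $p\in(1,2)$, independent of $L$, such that
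\begin{equation}\label{hyp}
\|\varphi*\nu_L\|_2\le\|\varphi\|_p\qquad\text{for all }\varphi\ge0\text{ on }\Z/b^L\Z .
\end{equation}
Let $L=1$ and let $\varphi$ have mean $1$. The non-trivial Fourier coefficients of $\nu_1$ have modulus less than $1$, so $\|\varphi*\nu_1\|_2^2\le\|\varphi\|_2^2-c\|\varphi-1\|_2^2$ with $c>0$. The ratio $(\|\varphi\|_2^2-\|\varphi\|_p^2)/\|\varphi-1\|_2^2$ tends to $0$ uniformly as $p\to2$, by Taylor's formula near $\varphi=1$ and by compactness elsewhere. This gives $p$.

For $L>1$, let $\Psi(d)$ be the $p$-norm of $\varphi$ on the class of $d$ modulo $b$. By the triangle inequality and the case $L-1$, the $2$-norm of $\varphi*\nu_L$ on that class is at most $(\Psi*\nu_1)(d)$. Hence $\|\varphi*\nu_L\|_2\le\|\Psi*\nu_1\|_2\le\|\Psi\|_p=\|\varphi\|_p$, proving \eqref{hyp}.

For $x\in\T$ and $0\le A<b^L$, put $\varphi_x(A)=f(x+A\alpha)+f(x+(A-b^L)\alpha)$. Then $(f*\nu_L^\alpha)(x+A\alpha)\le(\varphi_x*\nu_L)(A)$. With $\lambda=2/p-1$, \eqref{hyp} and H\"older's inequality give
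$$\|f*\nu_L^\alpha\|_2^2\le\int\|\varphi_x\|_p^2\,dx\le\Big(\int\|\varphi_x\|_1^2\,dx\Big)^{\lambda}\Big(\int\|\varphi_x\|_2^2\,dx\Big)^{1-\lambda}.$$
The last integral is at most $4\|f\|_2^2$, and $x\mapsto\|\varphi_x\|_1$ is a sum of two translates of $f*U_L^\alpha$.
\end{proof}

\subsection{The Fourier estimate}

\begin{pro}\label{psum}
For every $\gamma>0$ there is $\theta=\theta(b,\gamma)\in(0,1/4)$ such that, uniformly for integers $N/3\le j_0<j_1\le N$,
$$\sum_{|k|\le b^{\theta(j_1-j_0)}}\exp\Big(-\gamma\sum_{j_0<j\le j_1}\|kq/b^j\|^2\Big)\le q^{o(1)} .$$
\end{pro}

\begin{proof}
Choose $\rho$ so small that $|1-\rho+\rho e^{2\pi i\xi}|^2\ge e^{-\gamma\|\xi\|^2}$ for all $\xi$. Take $\lambda$ from Lemma \ref{lconv}, and put $\theta=\lambda/4$ and $R=b^{\theta(j_1-j_0)}$. Fix $0<\ep<1$ and an integer $m\ge4/(\lambda\ep)$. We may assume $j_1-j_0\ge m$. Let
$$L=\lfloor(j_1-j_0)/m\rfloor,\qquad t_i=j_0+iL,\qquad\alpha_i=q/b^{t_i},$$
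and let $f\ge0$ be the Fej\'er kernel with $\hat f(k)=(1-|k|/\lceil2R\rceil)_+$. By Parseval's identity, the sum in the statement is at most $4\|f*\nu_L^{\alpha_1}*\dots*\nu_L^{\alpha_m}\|_2^2$.

Let $I\subset\{1,\dots,m\}$ contain each index independently with probability $\lambda$, and let $f_I$ be the convolution of $f$ with the measures $U_L^{\alpha_i}$, $i\in I$. Applying Lemma \ref{lconv} to one factor at a time gives
$$\log\|f*\nu_L^{\alpha_1}*\dots*\nu_L^{\alpha_m}\|_2^2\le m\log4+\E\log\|f_I\|_2^2 .$$
In the notation of Lemma \ref{lruns}, the $k$th Fourier coefficient of $U_L^{\alpha_i}$ has modulus at most $b^{-L}/\eta_i$, and $\eta_i\le1$. So if $\#I\ge\lambda m/2$, that lemma yields
$$\|f_I\|_2^2\le1+\sum_{0<|k|\le2R}\big(|k|q^{\ep}b^{-L\#I}\big)^2\ll1+R^3b^{-\lambda mL}q^{2\ep}\ll q^{2\ep}.$$
By Chebyshev's inequality, $\#I<\lambda m/2$ has probability at most $\ep$, and in that case $\|f_I\|_2^2\ll R\le q$. Thus the sum is $\ll q^{3\ep}$.
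\end{proof}

\section{Upper bound for the Hausdorff dimension}\label{s3}

In this section $K$ is any missing-digit set. Majorizing an arc by a Fej\'er kernel gives, for any random variable $Y$ in $\T$, $y\in\T$ and $0<\delta<1/2$,
\begin{equation}\label{fejer}
\PP(\|Y-y\|\le\delta)\ll\delta\sum_{|k|\le1/\delta}\big|\E\,e^{2\pi ikY}\big| .
\end{equation}

\begin{lem}\label{lup}
There is $\tau_1=\tau_1(b,D)>0$ with the following property. Let $0<\tau\le\tau_1$ and $A=\{x\in K:\|qx-y\|\le q^{-\tau}\}$. Then, uniformly in $y$ and $v$,
\begin{align}
\mu_v(A)&\le q^{-\tau+o(1)}&&\text{if }|v|\le N/2,\label{up1}\\
\mu_v(A)&\le q^{-\tau+o(1)}\,b^{|v|\tau/(1+\tau)}&&\text{for every word }v.\label{up2}
\end{align}
\end{lem}

\begin{proof}
Let $h>0$ be a difference of two digits. There is $\gamma=\gamma(D)>0$ such that
$$|\hat\mu_v(kq)|\le\exp\Big(-\gamma\sum_{j>|v|}\|khq/b^j\|^2\Big).$$
Take $\theta=\theta(b,\gamma)$ and $\tau_1=\kappa\theta/5$. By \eqref{fejer} and Proposition \ref{psum} for the multiplier $hq$, the bound in \eqref{up1} holds whenever $|v|\le(1-2\tau/\theta)N$. This proves \eqref{up1}, and \eqref{up2} for these $v$.

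Put $M=(1+\tau)N$. Up to $q^{o(1)}$, the right side of \eqref{up2} is $b^{-(M-|v|)\tau/(1+\tau)}$, so we may assume $|v|\le M$. The set $A$ lies in intervals of length $\ll b^{-M}$ spaced $1/q$ apart. Hence
$$\mu_v(A)\ll b^{-\kappa(M-\max(|v|,N))}.$$
This suffices for $|v|\ge N$, because $\tau\le\kappa$. It also suffices for $(1-2\tau/\theta)N\le|v|\le N$, because then $M-|v|\le(1+2/\theta)\tau N\le\kappa N$.
\end{proof}

Take $q=a^n$ or $a^n-1$. On each cylinder of order $\lceil M\rceil$ that meets $\{\|qx\|<a^{-\tau n}\}$, one has $\|qx\|\ll q^{-\tau}$. By \eqref{up1}, the number of these cylinders is at most $q^{-\tau+o(1)}b^{\kappa M}=b^{(s(\tau)+o(1))M}$. Summing over $n$, we conclude that for $\tau\le\tau_1$,
\begin{equation}\label{upper}
\hd(K\cap W_a(\tau))\le s(\tau),\qquad\hd(K\cap R_a(\tau))\le s(\tau).
\end{equation}
The same covering argument bounds $\hd(\Ca\cap W_6(\tau))$ by $s(\tau)$ for small $\tau$. Indeed, $\mu$ is $T_3$-invariant, so $\|6^nx\|$ and $\|2^nx\|$ have the same law.

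\section{Lower bound for the Hausdorff dimension}\label{s4}

Let $x_0=u/(b-1)$ with $u\in D$, and set
$$E(q,\tau)=\big\{x\in K:\ \|q(x-x_0)\|\le q^{-\tau}\big\}.$$
We first show that this set has the expected measure when $x_0$ is a centre. We then show that it is well spread in every cylinder, and finally construct a Cantor subset.

\subsection{Changing the digit probabilities}

For $0<\delta<1/2$ let $\Phi_\delta(y)=\delta^{-1}(1-\|y\|/\delta)_+$. Then $\hat\Phi_\delta(0)=1$ and $0\le\hat\Phi_\delta(k)\le\min(1,(k\delta)^{-2})$. For a measure $\pi$ on $\Z$, write $\hat\pi(\xi)=\sum_y\pi(y)e^{2\pi iy\xi}$. We consider laws on the integers of $[-b^\ell,b^\ell]$ that satisfy
\begin{equation}\label{decay}
|\hat\pi(\xi)|\le\exp\Big(-c_1\sum_{P\le i<\ell}\|b^i\xi\|^2\Big)\qquad(\xi\in\T).
\end{equation}

\begin{lem}\label{lint}
Given $c_1>0$ and an integer $P\ge0$, there is $\tau_2=\tau_2(b,c_1,P)>0$ such that the following holds for every fixed $\ell>P$. Let $\pi_j^0,\pi_j^1$, $j\ge1$, be laws as in \eqref{decay}, which may depend on $n$. For $t\in[0,1]$, let $y_j$ be independent with laws $\pi_j^t=(1-t)\pi_j^0+t\pi_j^1$, and put
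$$Z(t)=\E\,\Phi_\delta\Big(q\sum_{j\ge1}y_jb^{-\ell j}\Big),\qquad\text{where }\delta\ge q^{-\tau_2}.$$
Then for $0<\ep\le1/2$,
$$\max_{1-\ep\le t\le1}Z(t)\ge\big(Z(0)\,q^{-o(1)}\big)^{C\log(1/\ep)},\qquad C=C(b,c_1,P,\ell).$$
\end{lem}

It is important that $\tau_2$ does not depend on $\ell$.

\begin{proof}
For an integer $m$, put $\beta_i=\|m/b^i\|$ and $\omega(m)=\sum_{i\ge1}\beta_i^2$. If $\beta_i<1/(2b)$, then $\beta_{i-1}=b\beta_i$. So $\beta_i\le\beta_{i-1}/2+2b\beta_i^2$ in all cases, and since $\beta_0=0$,
\begin{equation}\label{l1l2}
\sum_{i\ge1}\beta_i\le4b\,\omega(m).
\end{equation}

Let $\Omega$ be the complex $\eta$-neighbourhood of $[0,1]$, and define $\pi_j^t$ for $t\in\Omega$ by the same formula. Inequality \eqref{decay} holds for $t\in[0,1]$, and $|\hat\pi^1_j(\xi)-\hat\pi^0_j(\xi)|\le4\pi b^\ell\|\xi\|$. Hence for $t\in\Omega$,
$$|\hat\pi_j^t(mb^{-\ell j})|\le(1+C_\ell\,\eta\,\beta_{\ell j})\exp\Big(-c_1\sum_{\ell(j-1)<i\le\ell j-P}\beta_i^2\Big).$$
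Each of the $P$ omitted terms $\beta_i$, $\ell j-P<i\le\ell j$, is at most $b^P\beta_{\ell j+1}$. Put $2\gamma=c_1/(1+Pb^{2P})$. Multiplying over $j$ and using \eqref{l1l2}, we obtain
$$\prod_{j\ge1}|\hat\pi_j^t(mb^{-\ell j})|\le\exp\big((4bC_\ell\eta-2\gamma)\,\omega(m)\big)\le e^{-\gamma\omega(m)},$$
once $\eta$ is small enough in terms of $\ell$. It follows that
\begin{equation}\label{Zsum}
Z(t)=\sum_{k\in\Z}\hat\Phi_\delta(k)\prod_{j\ge1}\hat\pi_j^t(kqb^{-\ell j})
\end{equation}
extends holomorphically to $\Omega$.

Let $\tau_2=\theta(b,\gamma)/5$. The terms with $|k|>\delta^{-2}$ contribute $O(1)$. Proposition \ref{psum}, with $j_0=\lceil N/2\rceil$ and $j_1=N$, bounds the others. Thus $|Z|\le q^{o(1)}$ on $\Omega$. The two-constants theorem \cite[Section 4.3]{Ra} gives
$$Z(0)\le\Big(\max_{[1-\ep,1]}Z\Big)^{\chi}\Big(\sup_\Omega|Z|\Big)^{1-\chi},$$
where $\chi$ is the harmonic measure of the segment $[1-\ep,1]$ in $\Omega\setminus[1-\ep,1]$, seen from $0$. The segment has capacity $\ep/4$, so $\chi\gg_\Omega1/\log(1/\ep)$.
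\end{proof}

\subsection{Counting at a centre}

\begin{pro}\label{pcount}
If $x_0$ is a centre of $K$, there is $\tau_3>0$ such that $\mu(E(q,\tau))\ge q^{-\tau-o(1)}$ for every $0<\tau<\tau_3$.
\end{pro}

\begin{proof}
Let $b,u,h$ be as in Definition \ref{dcentre}. For a string of integers $z=z_1\dots z_m$, put $V(z)=\sum_i(z_i-u)b^{m-i}$.

\smallskip
\emph{Completing a word.} Choose $p\ge1$ with $b^{2p}\equiv b^p\pmod h$, and put $P=(h+1)p$. We claim that for each word $z$ there is $z^*\in D^{hp}$, depending only on $V(z)$ modulo $h$, such that $h$ divides $V(zz^*u^p)$. Here $u^p$ means $p$ copies of $u$.

Indeed, $V(zz^*u^p)\equiv b^pV(z)+b^pV(z^*)$ modulo $h$. The residue $-b^pV(z)$ lies in the subgroup of $\Z/h\Z$ generated by the elements $(d-u)b^{p+i}$ with $d\in D$ and $0\le i<p$. It is therefore a sum of at most $h$ of them. Each of these is produced by one block of length $p$ in $z^*$, all of whose digits but one equal $u$.

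\smallskip
\emph{Two kinds of blocks.} For $\ell>P$, define two random strings of length $\ell$.
\begin{itemize}
\item Type $0$: the entries are independent, and equal $u-h$, $u$, $u+h$ with probabilities $1/4$, $1/2$, $1/4$.
\item Type $1$: the string is $z\,z^*\,u^{p-1}\,(u+h)$, with $z$ uniform in $D^{\ell-P}$.
\end{itemize}
In both cases $V/h$ is an integer. Denote its laws by $\pi^0$ and $\pi^1$. If $x_1x_2\dots$ is any concatenation of such strings, and $y_j$ is the value of $V/h$ on the $j$th one, then
$$x:=\sum_{i\ge1}x_ib^{-i}=x_0+h\sum_{j\ge1}y_jb^{-\ell j}\in K+\Z .$$
The membership is clear under (C1). Under (C2), truncate after finitely many strings and carry out the borrows from right to left. The entries $0$, $h$, $-h$ become $0$ or $b-1$, $h$ or $h-1$, $b-h$ or $b-h-1$. The last entry $h$ of a string of type $1$ absorbs any borrow, so the rest of that string is unchanged. All resulting digits lie in $D$, and $K+\Z$ is closed.

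We have
$$\hat\pi^0(\xi)=\prod_{0\le i<\ell}\cos^2(\pi b^i\xi)\ge0 .$$
For $\pi^1$, condition on $z$ up to exchanges of the digits $u$ and $u+h$. Such exchanges do not alter $z^*$, and therefore
$$|\hat\pi^1(\xi)|\le\prod_{P\le i<\ell}\Big(1-\frac2{\#D}\big(1-|\cos(\pi b^i\xi)|\big)\Big).$$
So both laws satisfy \eqref{decay} with $c_1$ and $P$ independent of $\ell$. Let $\tau_3=\tau_2(b,c_1,P)$.

\smallskip
\emph{The count.} Apply Lemma \ref{lint} to the multiplier $hq$, with $\delta=q^{-\tau}/2$ and $\ep=(\#D)^{P-\ell}$. At $t=0$ every term of \eqref{Zsum} is non-negative, so $Z(0)\ge1$. Hence $Z(t)\ge q^{-o(1)}$ for some $t\ge1-\ep$. For this $t$, since $\Phi_\delta\le1/\delta$,
\begin{equation}\label{prob}
\PP\big(\|q(x-x_0)\|\le\delta\big)\ge q^{-\tau-o(1)} .
\end{equation}

The atoms of $\pi^t$ are at most $2\ep$. All tails $\sum_{i\ge1}x_{j+i}b^{-i}$ lie in $[-1,1]$. So if $x$ lies in a given interval of length $b^{-\ell m}$, each of $y_1,\dots,y_m$ has at most four possible values once the earlier ones are known. The interval thus has probability at most $(8\ep)^m$. Given $\zeta>0$, we can therefore fix $\ell$ so large that every interval of length $r$ has probability $\ll r^{\kappa-\zeta}$.

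Take $r=\delta/q$. By \eqref{prob}, there are at least $q^{-\tau-o(1)}r^{-\kappa+\zeta}$ points of $K$, at mutual distances at least $r$, with $\|q(x-x_0)\|\le\delta$. Their $r$-neighbourhoods in $K$ lie in $E(q,\tau)$, so $\mu(E(q,\tau))\ge q^{-\tau-o(1)}r^{\zeta}$. As $\zeta$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Distribution inside cylinders}

The factor $q^{o(1)}$ leaves open the possibility that $E(q,\tau)$ misses a given cylinder altogether. We exclude this by using the shift $T_b$. Say that a compact set $F\subset[w]$ is \emph{$s$-thick in $[w]$} if every cover of $F$ by cylinders $[wv]$ satisfies $\sum b^{-s|v|}\ge1/4$.

Let $\mathcal Z_w$ be the set of words in which $w$ occurs at the end and nowhere else. The waiting time for $w$ has an exponential tail, so there is $c_w\in(0,1]$ with
$$\sum_{z\in\mathcal Z_w}\mu[z]\,b^{c_w|z|}\le2 .$$
When $w$ is empty, $\mathcal Z_w$ consists of the empty word and we take $c_w=1$. In the next lemma, $x_0=u/(b-1)$ need not be a centre.

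\begin{lem}\label{lthick}
Fix a word $w$ and $\tau,\ep>0$ with $\tau+\ep\le\tau_1$ and $s:=s(\tau)-16\ep>0$. Put $c=\min(c_w,\kappa-s)$. If $n$ is large and
$$\mu(E(q,\tau+\ep))\ge q^{-\tau-\ep-c\ep/2},$$
then $E(q,\tau)\cap[w]$ is $s$-thick in $[w]$.
\end{lem}

\begin{proof}
Write $E=E(q,\tau)$, $E'=E(q,\tau+\ep)$ and $J=\lfloor\ep N\rfloor$. Since $bx_0\equiv x_0$ modulo $1$, we have $T_b^jE'\subset E$ for $0\le j\le J$. Suppose that the cylinders $[wv]$, $v\in\mathcal V$, cover $E\cap[w]$ and that $\sum_{v\in\mathcal V}b^{-s|v|}<1/4$.

Let $B$ be the set of $x\in K$ with the following property: whenever $j\le J$ and $T_b^jx\in[w]$, there is $v\in\mathcal V$ with $|v|\le N/4$ and $T_b^jx\in[wv]$. Reading from the left, almost every $x\in B$ begins with a word $z_0v_1z_1\dots v_iz_i$ of length greater than $J$, where the $z$'s are in $\mathcal Z_w$ and the $v$'s in $\mathcal V$. As $\sum_{v\in\mathcal V}\mu[v]b^{c|v|}<1/4$, we get
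$$\mu(B)\le b^{-cJ}\sum_{i\ge0}2^{i+1}4^{-i}\ll q^{-c\ep}.$$
Membership of $B$ depends on at most $N/2$ initial digits. By \eqref{up1},
$$\mu(E'\cap B)\le q^{-\tau-\ep-c\ep+o(1)}.$$

Each point of $E'\setminus B$ lies in $E\cap T_b^{-j}[wv]$ for some $j\le J$ and some $v\in\mathcal V$ with $|v|>N/4$. Applying \eqref{up2} on the cylinders of order $j+|wv|$ gives
$$\mu(E'\setminus B)\le q^{-\tau+\ep+o(1)}\sum_{v\in\mathcal V,\ |v|>N/4}b^{-s(\tau)|v|}\le q^{-\tau-3\ep+o(1)} .$$
Together these two bounds contradict the hypothesis.
\end{proof}

\subsection{The Cantor subset and its measure}

The following is a form of Falconer's large intersection construction \cite{Fa}.

\begin{lem}\label{lcantor}
Let $G_1,G_2,\dots$ be open subsets of $K$, and let $s_i\to s>0$ with $s_i>0$. Suppose that for every $i$ and every word $w$, the set $G_i$ contains a compact set that is $s_i$-thick in $[w]$. Then $\bigcap_iG_i$ carries a probability measure that vanishes on every set of dimension less than $s$.
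\end{lem}

\begin{proof}
We define the measure $\nu$ on cylinders of orders $0=l_0<l_1<\dots$. For each word $w$ of length $l_{i-1}$, take a thick set $F_w\subset G_i\cap[w]$. By Frostman's lemma on a tree (the max-flow min-cut theorem), $F_w$ carries a probability $\nu_w$ with $\nu_w[wv]\le4b^{-s_i|v|}$ for all $v$. Choose $l_i\ge l_{i-1}+i$ so large that every cylinder of order $l_i$ meeting some $F_w$ lies in $G_i$. Put $\nu[wv]=\nu[w]\,\nu_w[wv]$ for $|wv|\le l_i$.

The resulting measure is carried by $\bigcap_iG_i$. For $l_{i-1}<|v|\le l_i$,
$$-\log_b\nu[v]\ge\sum_{j<i}s_j(l_j-l_{j-1})+s_i(|v|-l_{i-1})-i\log_b4=(s-o(1))|v|$$
as $|v|\to\infty$. The mass distribution principle finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $\tau_0=\min(\tau_1,\tau_3)$. The upper bounds are \eqref{upper}. Let $q_n=a^n$ in case (1) and $q_n=a^n-1$ in case (2). In either case $q_nx_0\in\Z$ for infinitely many $n$, and we use only these $n$. Put
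\begin{equation}\label{Gi}
G_i=\big\{x\in K:\ \|q_nx\|<a^{-\tau n}\ \text{ for some } n\ge i\big\}.
\end{equation}
If $\tau<\tau'<\tau_0$ and $n$ is large, then $E(q_n,\tau')\subset G_i$. By Proposition \ref{pcount} and Lemma \ref{lthick}, for each word $w$ and each small $\ep>0$, the set $E(q_n,\tau')\cap[w]$ is $(s(\tau')-16\ep)$-thick in $[w]$ for large $n$. Let $\tau'\to\tau$ and $\ep\to0$ as $i\to\infty$. Lemma \ref{lcantor} gives $\hd\bigcap_iG_i\ge s(\tau)$.
\end{proof}

\section{Lower bound without a centre}\label{s5}

Without a symmetric choice of digits, the positivity used in Proposition \ref{pcount} is lost. We now assume only that $x_0=u/(b-1)$ with $u\in D$ and $\min D<u<\max D$.

\subsection{A substitute for the box principle}

The first step of the next proof is the rank argument used for the Sperner capacity of directed graphs \cite{CF,Al}.

\begin{lem}\label{lhit}
Let $H\subset H'$ be finite non-empty sets of integers with $\min H'<\min H$ and $\max H<\max H'$. There are $c,C>0$ such that the following holds. For every finite family of $\alpha_j\in\T$ and $u_j\in H$, and every Borel set $A\subset\T$ with $|A|>0$, there are independent random variables $x_j\in H'$, each taking every value in $H'$ with probability at least $c$, such that
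$$\E\,\Big|A\cap\Big(A-\sum_j(x_j-u_j)\alpha_j\Big)\Big|\ge c\,|A|^C .$$
\end{lem}

\begin{proof}
For $d\in H$, the set $H'-d$ contains $0$ and integers of both signs. So there are $Q\ge2$ and closed walks $\sigma_d:\Z/Q\Z\to\Z$, $d\in H$, such that the steps $\sigma_d(i+1)-\sigma_d(i)$ lie in $H'-d$ and include all its elements.

We claim that for some $c_0>0$ and all $m\ge1$, each $S\subset(\Z/Q\Z)^m$ of density at least $e^{-c_0m}$ contains $z,z'$ such that $z'-z\in\{0,1\}^m$ has at least $c_0m$ ones. Let $S'\subset S$ be a maximal subset with mutual Hamming distances at least $c_0m$. If $c_0$ is small, then $\#S'>(Q-1)^m$. Let $\mathsf S$ be the cyclic shift matrix of order $Q$. The matrix $(\mathsf I-\mathsf S)^{\otimes m}$ has rank $(Q-1)^m$ and unit diagonal, and its $(z,z')$ entry vanishes unless $z'-z\in\{0,1\}^m$. Its restriction to $S'\times S'$ cannot be the identity, which proves the claim.

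Take $m=\lceil c_0^{-1}\log(2/|A|)\rceil$. Choose independently a uniform $y\in\T$, uniform $e_j\in\Z/Q\Z$, and labels $l_j$ that equal $0$ with probability $1/2$ and are otherwise uniform in $\{1,\dots,m\}$. For $z\in(\Z/Q\Z)^m$, with the convention $z_0=0$, put
$$Y(z)=y+\sum_j\sigma_{u_j}(e_j+z_{l_j})\,\alpha_j .$$
Each $Y(z)$ is uniform in $\T$. Hence, with probability at least $|A|/2$, the set $\{z:Y(z)\in A\}$ has density at least $|A|/2$. By the claim, some fixed pair $z,z'$ as above satisfies
$$\PP\big(Y(z)\in A,\ Y(z')\in A\big)\ge(2Q)^{-m}|A|/2 .$$
The variables $x_j=u_j+\sigma_{u_j}(e_j+z'_{l_j})-\sigma_{u_j}(e_j+z_{l_j})$ are independent, and take each value in $H'$ with probability at least $c_0/(2Q)$. Since $Y(z)$ is independent of them, the probability just estimated is the expectation in the lemma.
\end{proof}

\subsection{Improving the count}

\begin{pro}\label{papprox}
For every $k\ge1$ and every sufficiently small $\tau>0$, one has $\mu(E(q,\tau))\ge q^{-\tau-\tau^k}$ for all large $n$.
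\end{pro}

\begin{proof}
Put $L=k+1$ and pass to base $b^L$. For $0\le i\le L$, let $H_i$ be the set of new digits whose first $L-i$ old digits equal $u$. From now on $b,D,u$ refer to the new base. Then $H_0=\{u\}$, $H_L=D$, and each pair $H_i\subset H_{i+1}$ is as in Lemma \ref{lhit}. The differences of $H_1$ and of $D$ generate the same group $h\Z$. Constants named $c$ or $C$ below do not depend on $\tau$ or $q$.

For $x\in D^{2N}$, put $F(x)=\sum_{j\le2N}(x_j-u)q/b^j\in\T$. Whatever the later digits, this differs from $q(x-x_0)$ by $O(1/q)$. Call a product law on $D^{2N}$ \emph{regular} if each factor gives mass at least $c$ to every element of $H_1$. Here $c\le1/\#D$ is small enough for all the above instances of Lemma \ref{lhit}. Under a regular law, the law of $(x_j-u)/h$ satisfies \eqref{decay} with $\ell=1$, $P=0$ and a fixed $c_1$.

Let $\delta_i=5^{i-L-1}q^{-\tau}$. We show by induction that, for $1\le i\le L$, there is a regular law carried by $H_i^{2N}$ with
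\begin{equation}\label{ind}
\PP(\|F\|\le\delta_i)\ge\delta_i\,q^{-\Delta_i},\qquad\Delta_i=C_i\tau^i .
\end{equation}
For $i=1$, apply Lemma \ref{lhit} with all $u_j=u$ and with $A$ an arc of length $\delta_1$. Now assume \eqref{ind} for some $i<L$, and write $\delta=\delta_i$, $\Delta=\Delta_i$.

\smallskip
\emph{Finding a solution that is typical in two windows.} Choose $2m+1$ disjoint intervals of positions in $(N/2,N]$, where $m$ is a fixed integer comparable to $1/\tau$. Let $F_l$ be the contribution of the $l$th interval to $F$. By \eqref{fejer} and Proposition \ref{psum}, the intervals can be taken long enough that
\begin{equation}\label{flat}
\sup_y\PP(\|F_l-y\|\le2\delta)\le\delta q^{o(1)} .
\end{equation}
Put $\eta=q^{-2\Delta/m}$ and $Y_l=F_{2l-1}+F_{2l}$ for $l\le m$. Call a value $y$ of $Y_l$ \emph{rare} if $\PP(\|Y_l-y\|\le\delta)<\eta\delta$. Covering $\T$ by arcs of length $\delta$ shows that $Y_l$ is rare with probability at most $2\eta$. By independence and \eqref{flat} for the last interval, the probability that all $Y_l$ are rare and $\|F\|\le\delta$ is at most $(2\eta)^m\delta q^{o(1)}<\delta q^{-\Delta}$. So there are $x'\in H_i^{2N}$ and $l\le m$ such that $\|F(x')\|\le\delta$ and $y_0=Y_l(x')$ is not rare.

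\smallskip
\emph{Resampling the other digits.} Define
$$f(y)=\delta^{-1}\PP(\|F_{2l-1}-y\|\le2\delta),\qquad\tilde f(y)=\delta^{-1}\PP(\|F_{2l}-y_0+y\|\le2\delta).$$
Both functions have integral $4$ and are at most $q^{o(1)}$. As $y_0$ is not rare, $\int f\tilde f\ge3\eta$. Let $A$ be the set where both are at least $\eta/4$. Its complement contributes at most $2\eta$ to this integral, so $|A|\ge\eta q^{-o(1)}\ge\eta^2$. For every $z\in\T$,
\begin{equation}\label{minor}
\PP(\|Y_l-y_0+z\|\le4\delta)\ge\frac\delta4\int f(y)\tilde f(y+z)\,dy\ge\frac{\delta\eta^2}{64}\,|A\cap(A-z)| .
\end{equation}
Keep the old law on the two intervals that define $Y_l$. On all other positions, use the law given by Lemma \ref{lhit} for $A$, $u_j=x'_j$, $\alpha_j=q/b^j$ and $H'=H_{i+1}$. The new law is regular, and
$$F(x)=F(x')+(Y_l-y_0+z),$$
where $z=\sum(x_j-x_j')\alpha_j$ is summed over those other positions. By \eqref{minor}, $\PP(\|F\|\le5\delta)\ge5\delta\eta^{C}$ for large $n$. Since $m$ is comparable to $1/\tau$, this is \eqref{ind} for $i+1$.

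\smallskip
\emph{Passing to $\mu$.} Extend the law obtained for $i=L$ by uniform digits after position $2N$. Apply Lemma \ref{lint} to interpolate from it to $\mu$, with multiplier $hq$, $\delta=2\delta_L$ and $\ep=\tau^L$. By \eqref{ind}, $Z(0)\gg q^{-\Delta_L}$. Hence, for some $t\ge1-\ep$, the interpolated law gives $E(q,\tau)$ mass at least $q^{-\tau-C\tau^L\log(1/\tau)}$. This law is at most $(1+b\ep)^{2N}\mu$. As $L=k+1$, the proposition follows for small $\tau$.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}

The upper bounds were proved in Section \ref{s3}. For the lower bounds we apply Lemma \ref{lcantor} to open sets defined as in \eqref{Gi}. So we fix a word $w$, and look for a thick set of solutions in $[w]$ with $n$ arbitrarily large.

\smallskip
\emph{Subexponential speeds.} In base $9$ we have $D=\{0,2,6,8\}$. Take $u=2$, so that $x_0=1/4$, and $q=2^n$. Let $\tau\le c_w$ be small and $\ep=\tau$. In Lemma \ref{lthick} we then have $c\ge\tau$, and its hypothesis follows from Proposition \ref{papprox} with $k=3$. So $E(q,\tau)\cap[w]$ is $(s(\tau)-16\tau)$-thick, and its points satisfy $\|2^nx\|\le2^{-\tau n}<\psi(n)$ for large $n$. As $\tau$ can be arbitrarily small, (2) follows.

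\smallskip
For (1), put $\ep=\tau^{k+1}$ and $\tau'=\tau+\ep$.

\smallskip
\emph{Recurrence in base $2$.} Work in base $27$ with $u=2$, so that $x_0=1/13$. Take $n$ such that $13\cdot27^{|w|}$ divides $2^n-1$, and put $q=27^{-|w|}(2^n-1)$. If the expansion of $x$ is $w$ followed by that of $y\in\Ca$, then $(2^n-1)x\equiv q(y-x_0)$ modulo $1$.

Apply Lemma \ref{lthick} to $\tau'$, $\ep$ and the \emph{empty} word. Here $c\ge\tau/2$, and the hypothesis follows from Proposition \ref{papprox}, with $k+3$ in place of $k$, for $\tau$ below a threshold independent of $w$. Prefixing $w$ to the points of $E(q,\tau')$ gives a set of solutions that is $s$-thick in $[w]$, where $s=s(\tau')-16\ep\ge s(\tau)-\tau^k$.

\smallskip
\emph{Approximation in base $6$.} Work in base $3$. Let
$$E=\{y\in\Ca:\|2^ny\|\le6^{-\tau'n}\},\qquad r=\tau'n\log_36,\qquad M=r+n\log_32 .$$
Then $r/(n+M)=\tau'/(1+\tau')$. Proposition \ref{papprox}, used in base $9$ with $x_0=1/4$ and with $k+2$ in place of $k$, gives $\mu(E)\ge3^{-r-\ep n}$. The points of $F=[w]\cap T_3^{-n}E$ satisfy $\|6^nx\|<6^{-\tau n}$. Let $\nu$ be the normalized restriction of $\mu$ to $F$.

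If $|wv|\le n$, then $\nu[wv]=3^{-\kappa|v|}$. If $|wv|=n+j$ with $j>0$, then \eqref{up2}, or the trivial bound when $j>M$, gives
$$\nu[wv]\le3^{-\kappa|v|+\ep n+r\min(j/M,\,1)+o(n)}\le3^{-(s(\tau')-2\ep)|v|},$$
because $\min(j/M,1)\le(n+j)/(n+M)$. So $F$ is $(s(\tau')-2\ep)$-thick in $[w]$, and $s(\tau')-2\ep\ge s(\tau)-\tau^k$. \qed

\section{Applications}\label{s6}

\subsection{Mahler's question for sets with one missing digit}

Let $K$ be the middle-fifth set, or let $b\ge6$ and let $D$ omit a single digit $d\notin\{0,b-1\}$. Then $0$ is a centre: take $h=1$ in (C2) if $d\notin\{1,b-2\}$, and $h=3$ otherwise. Let
$$v_a(x)=\sup\{\tau\ge0:\ x\in W_a(\tau)\}.$$
This exponent measures the longest runs of the digit $0$, or of the digit $a-1$, in the base $a$ expansion of $x$, relative to their position. It can be prescribed in all coprime bases at once, with no further loss of dimension.

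\begin{thm}
Let $0$ be a centre of $K$ and let $0<\tau<\tau_0$. Then
$$\hd\big\{x\in K:\ v_a(x)=\tau\ \text{ for every } a\ge2\text{ coprime to }b\big\}=s(\tau).$$
\end{thm}

\begin{proof}
The upper bound follows from \eqref{upper}. The number $\tau_0$ does not depend on $a$, so Lemma \ref{lcantor} applies to an enumeration of the sets \eqref{Gi} for all $i$ and all $a$. The measure it provides is carried by $\bigcap_aW_a(\tau)$. By \eqref{upper}, it gives no mass to $W_a(\tau')$ for any $\tau'>\tau$.
\end{proof}

\subsection{Fractions with a fixed denominator near a Cantor set}

The number of fractions close to $K$ is the one predicted by the random model.

\begin{cor}
Let $0$ be a centre of $K$, let $a\ge2$ be coprime to $b$, and let $0<\tau<\tau_0$. Then, as $n\to\infty$,
$$\#\big\{p\in\Z:\ \operatorname{dist}(p/a^n,K)\le a^{-(1+\tau)n}\big\}=a^{n(\kappa-(1-\kappa)\tau+o(1))}.$$
\end{cor}

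\begin{proof}
Put $q=a^n$ and $r=q^{-1-\tau}$. The balls of radius $2r$ about these fractions are disjoint for large $n$, and each has $\mu$-measure comparable to $r^\kappa$. Their union contains $E(q,\tau)$ and lies in $\{\|qx\|\le2q^{-\tau}\}$. By Proposition \ref{pcount} and \eqref{up1}, its measure is $q^{-\tau+o(1)}$.
\end{proof}

\subsection{Recurrence when the digits contain a progression}

For recurrence, the arithmetic condition on the centre can always be met when $0$ is a digit.

\begin{thm}
Suppose that $D$ contains $0$ and a non-trivial three-term arithmetic progression, and let $a\ge2$ be coprime to $b$. Then for all sufficiently small $\tau>0$,
$$\hd(K\cap R_a(\tau))=\hd K+\hd R_a(\tau)-1 .$$
\end{thm}

\begin{proof}
Let $u-h,u,u+h\in D$. Choose $p\ge1$ with $b^p\equiv1\pmod a$, and let $Q$ be the largest divisor of $b^p-1$ composed of primes dividing $a$. Take $m>Q$ coprime to $a$, and put
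$$u'=u\big(1+b^p+\dots+b^{p(Q-1)}\big).$$
Then $u'$ and $u'\pm h$ are digits of $K$ in base $b^{pm}$, so $x_0=u'/(b^{pm}-1)$ is a centre. Now $Q$ divides $u'$, and $(b^{pm}-1)/(b^p-1)\equiv m\pmod a$. Hence the denominator of $x_0$ is coprime to $a$, and Theorem \ref{t1}(2) applies.
\end{proof}

\end{document}
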